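\documentclass[reqno,12pt,a4paper]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\R}{\mathbb R}
\newcommand{\Ht}{\mathcal H}
\newcommand{\Av}{\mathcal A}
\newcommand{\E}{\mathcal E}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}

\title[Weak type $(1,1)$ jump inequalities for diffusions]
{Weak type $(1,1)$ jump inequalities for nonsymmetric diffusions in nondoubling spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the maximal operator and the jump quasi-seminorm of order $2$ of a nonsymmetric diffusion semigroup are of weak type $(1,1)$ whenever a Hardy inequality holds at a scale where the parabolic Harnack inequality is valid. No global kernel estimate is needed. The theorem covers all uniformly elliptic divergence form operators with measurable coefficients on Gaussian space, on $\R^n$ with a large class of other weights, and on every complete manifold with a lower Ricci bound and a spectral gap.

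We also show that positive Bakry--\'Emery curvature is not enough. There is a smooth, uniformly convex potential in the plane for which both inequalities fail.
\end{abstract}

\maketitle

\section{Introduction}

This paper concerns the behaviour on $L^1$ of the semigroup $(\Ht_t)_{t>0}$ generated by
\[
\mathcal Lf=e^{V}\dv\big(e^{-V}A\nabla f\big)
\]
on a complete, connected Riemannian manifold $M$. Here $V$ is a continuous real function. The coefficients $A(x)$ form a measurable field of real endomorphisms of the tangent spaces, not necessarily symmetric, such that
\begin{equation}\label{ell}
\langle A\xi,\xi\rangle\ge\Lambda^{-1}|\xi|^2,\qquad |A\xi|\le\Lambda|\xi|
\end{equation}
for some $\Lambda\ge1$. The reference measure is $d\mu=e^{-V}d\mathrm{vol}$. It may be finite or infinite, and it need not be doubling.

The model case is the general Ornstein--Uhlenbeck operator $\frac12\tr(Q\nabla^2)+\langle Bx,\nabla\rangle$ in $\R^n$, where $Q$ is positive definite and the eigenvalues of $B$ have negative real parts. It corresponds to $V(x)=\frac12\langle Q_\infty^{-1}x,x\rangle$ and $A=-Q_\infty B^*$, with $Q_\infty$ the solution of $BQ_\infty+Q_\infty B^*=-Q$.

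For a function $\varphi$ on an interval $\mathcal I\subseteq\R_+$ and $1\le\varrho<\infty$, the variation seminorm is
\[
\|\varphi\|_{v(\varrho),\mathcal I}=\sup_{t_0<\dots<t_J}\Big(\sum_{i=1}^J|\varphi(t_i)-\varphi(t_{i-1})|^\varrho\Big)^{1/\varrho}.
\]
The jump counting function $N_\lambda(\varphi:\mathcal I)$ is the supremum of those $J$ for which $\mathcal I$ contains points $s_1<t_1\le s_2<\dots\le s_J<t_J$ with $|\varphi(t_i)-\varphi(s_i)|>\lambda$ for each $i$. It dominates the variant in which $s_{i+1}=t_i$ is required. We set $\Ht_*f=\sup_{t>0}|\Ht_tf|$ and
\[
J_2^{1,\infty}(\Ht_tf:t>0)=\sup_{\lambda>0}\big\|\lambda\,N_\lambda(\Ht_tf(\cdot):\R_+)^{1/2}\big\|_{L^{1,\infty}(\mu)}.
\]

On $L^p$, $1<p<\infty$, maximal and variational inequalities follow from general semigroup theory \cite{St,LX}. Nothing of the kind is true for $p=1$, as Ornstein's example \cite{Or} shows, and the endpoint has been treated one semigroup at a time. In the Gaussian case, the weak type $(1,1)$ of $\Ht_*$ is due to Muckenhoupt \cite{Mu} for $n=1$, to Sj\"ogren \cite{Sj} for $Q=-B=I_n$, and to Casarino, Ciatti and Sj\"ogren \cite{CCS1} in general. The last three authors went on to prove weak type variational and jump inequalities \cite{CCS2,CCS3}, and then the $L^p$ jump inequality \cite{CCS4}. The heat maximal operator is also known to be of weak type $(1,1)$ on noncompact symmetric spaces \cite{An}, on Damek--Ricci spaces \cite{ADY}, for the Laplacian with drift \cite{LSW} and for the inverse Gaussian measure \cite{Sa}. All these endpoint proofs rest on an explicit kernel or on sharp global bounds for it.

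Our purpose is to find a general principle behind these results. Let $r:M\to(0,\infty)$ be a $1$-Lipschitz function, and put
\[
\rho(x,t)=\min\big(\sqrt t,\,r(x)\big).
\]
Write $\bar u$ for the $\mu$-mean of $u$ if $\mu(M)<\infty$, and let $\bar u=0$ otherwise. We consider two conditions.

\smallskip
\noindent\textbf{(H1)} \emph{Harnack inequality up to scale $r$.} There is a $C_1\ge1$ such that for $0\le f\in L^1(\mu)$
\[
\Ht_tf(y)\le C_1\,\Ht_sf(x)\quad\text{if}\quad d(x,y)\le\rho(x,t),\quad \rho(x,t)^2\le s-t\le2\rho(x,t)^2 .
\]
\textbf{(H2)} \emph{Hardy inequality at scale $r$.} There is a $C_2$ such that
\[
\int\frac{|u-\bar u|^2}{r^2}\,d\mu\le C_2\int|\nabla u|^2\,d\mu,\qquad u\in W^{1,2}(\mu).
\]

The first condition is local and becomes easier when $r$ is small. The second does not involve $A$ and becomes easier when $r$ is large. Our main result says that it is enough for the two to meet.

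\begin{theorem}\label{main}
Assume that \textup{(H1)} and \textup{(H2)} hold with the same function $r$. Then for all $f\in L^1(\mu)$
\begin{equation}\label{mainineq}
\|\Ht_*f\|_{L^{1,\infty}(\mu)}+J_2^{1,\infty}(\Ht_tf:t>0)\le C\,\|f\|_{L^1(\mu)},
\end{equation}
with $C=C(\Lambda,C_1,C_2)$.
\end{theorem}

By \cite[Lemma 2.12]{MSZ}, the $L^{1,\infty}$ quasinorm of the variation of order $\varrho>2$ is at most $C_\varrho J_2^{1,\infty}$. Thus $f\mapsto\|\Ht_tf\|_{v(\varrho),\R_+}$ is also of weak type $(1,1)$ for $\varrho>2$. The order $2$ in \eqref{mainineq} cannot be lowered, even in the Gaussian case \cite{CCS3}.

\begin{corollary}\label{cor:Rn}
Let $M=\R^n$, and let $V\in C^2(\R^n)$ satisfy
\begin{equation}\label{pot}
\sup_{\R^n}\frac{|\nabla^2V|}{1+|\nabla V|^2}<\infty,\qquad
\liminf_{|x|\to\infty}\frac{|\nabla V|^2-\Delta V}{1+|\nabla V|^2}>0.
\end{equation}
Then \eqref{mainineq} holds for every measurable $A$ satisfying \eqref{ell}, with $C=C(n,V,\Lambda)$.
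\end{corollary}

For quadratic $V$ and constant $A$, this gives a new proof of the main theorems of \cite{Sj,CCS1,CCS3}. Condition \eqref{pot} also holds for every $V$ with $c\,I_n\le\nabla^2V\le C\,I_n$, for $|x|^q$ with $q\ge1$ (smoothed at the origin), for the double well $(|x|^2-1)^2$, for $-|x|^2$, and for nonzero linear functions.

\begin{corollary}\label{cor:M}
Let $V=0$. Assume that the Ricci curvature of $M$ is bounded below and that $M$ has a spectral gap, in the sense that $\|u-\bar u\|_2\le C\|\nabla u\|_2$ for $u\in W^{1,2}$. Then \eqref{mainineq} holds for the heat semigroup, and more generally for every measurable $A$ satisfying \eqref{ell}.
\end{corollary}

No symmetry and no bound on the injectivity radius is assumed. Besides the spaces of \cite{An,ADY}, the corollary covers Cartan--Hadamard manifolds of pinched negative curvature, nonamenable normal coverings of compact manifolds, and hyperbolic manifolds of finite volume. As far as we know, even the maximal inequality is new in the generality of either corollary. Our constants depend on the dimension, and we do not address that dependence; see \cite{SS} for the Euclidean heat semigroup.

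Many Gaussian inequalities, among them the Poincar\'e and logarithmic Sobolev inequalities and hypercontractivity, remain true under the Bakry--\'Emery condition $\nabla^2V\ge I_n$; see \cite{BGL}. One might therefore expect Corollary \ref{cor:Rn} to hold without any upper bound on the Hessian. Our second result shows that it does not.

\begin{theorem}\label{counter}
There exists $V\in C^\infty(\R^2)$ with $\nabla^2V\ge I_2$ such that, for the symmetric semigroup generated by $\Delta-\langle\nabla V,\nabla\rangle$, neither $\|\Ht_*f\|_{L^{1,\infty}(\mu)}$ nor $J_2^{1,\infty}(\Ht_tf:t>0)$ is controlled by $\|f\|_{L^1(\mu)}$.
\end{theorem}

\begin{corollary}\label{cor:div}
Normalize this measure $\mu$ to have mass $1$. There is an $F\in L^1(\mu^{\otimes\mathbb N})$ such that the product semigroup satisfies $\limsup_{t\to0}\Ht_t^{\otimes\mathbb N}F=\infty$ almost everywhere.
\end{corollary}

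Let us describe the proof of Theorem \ref{main}. For $f\ge0$, the truncation of $\Ht_tf$ at height $\alpha$ has total Dirichlet energy $O(\alpha\|f\|_1)$. If $\Ht_tf(x)$ exceeds $\alpha$ at a time $t\ge r(x)^2$, it stays of that size for a time $r(x)^2$, by (H1). By (H2), this consumes a fixed amount of energy. The same energy controls the time derivative on the set $\{\Ht_*f\le\alpha\}$. What remains is a jump inequality for ergodic averages, and it follows from Bishop's upcrossing inequality \cite{Bi}.

Several of the tools are classical. Truncated energies go back to De Giorgi, and $L^2$ estimates over the set where a maximal function is small to \cite{BG,FS}. For the relation between jumps and upcrossings in ergodic theory, see \cite{JKRW}. In Theorem \ref{counter}, the idea of storing mass far away and releasing it at prescribed times comes from Ornstein \cite{Or}; see also Tao \cite{Ta}. Our task is to achieve this with a convex potential.

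The article is organized as follows. Section \ref{s:sub} lists elementary properties of jumps, and Section \ref{s:set} contains the energy estimate. The maximal operator is treated in Section \ref{s:max} and the time derivative in Section \ref{s:der}. Section \ref{s:large} deals with large $t$. Sections \ref{s:diff} and \ref{s:erg} deal with small $t$ and complete the proof of Theorem \ref{main}. Corollaries \ref{cor:Rn} and \ref{cor:M} are derived in Section \ref{s:ex}, and Section \ref{s:counter} contains the counterexample.

\subsection*{Notation}
We write $X\lesssim Y$ for $X\le CY$, and $X\simeq Y$ if also $Y\lesssim X$. The constants depend only on $\Lambda,C_1,C_2$ in Sections \ref{s:sub}--\ref{s:erg}, and on the data of the corollaries in Section \ref{s:ex}. In Section \ref{s:counter} they are absolute unless they carry a subscript. A dot denotes differentiation in $t$, and $\|\cdot\|_p$ is the norm of $L^p(\mu)$.

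\section{Subadditivity}\label{s:sub}

It is immediate from the definitions that
\begin{equation}\label{sub}
\begin{gathered}
N_\lambda(\varphi+\psi:\mathcal I)\le N_{\lambda/2}(\varphi:\mathcal I)+N_{\lambda/2}(\psi:\mathcal I),\\
\lambda^2N_\lambda(\varphi:\mathcal I)\le\|\varphi\|_{v(2),\mathcal I}^2 .
\end{gathered}
\end{equation}

\begin{lemma}\label{blocks}
Let the interval $\mathcal I$ be a disjoint union of intervals $\mathcal I_k$. If $\sup_{\mathcal I_k}|\varphi|+\|\varphi\|_{v(1),\mathcal I_k}\le c_k$ for each $k$, then $\|\varphi\|^2_{v(2),\mathcal I}\le5\sum c_k^2$.
\end{lemma}

\begin{proof}
Consider an increasing sequence in $\mathcal I$. The squared increments with both endpoints in $\mathcal I_k$ add up to at most $c_k^2$. An increment from $\mathcal I_k$ to another interval $\mathcal I_l$ has square at most $2c_k^2+2c_l^2$, and each interval is entered at most once and left at most once.
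\end{proof}

\section{A general diffusion setting}\label{s:set}

The operator $-\mathcal L$ is the one associated with the closed sectorial form
\[
\E(u,v)=\int\langle A\nabla u,\nabla v\rangle\,d\mu,\qquad u,v\in W^{1,2}(\mu).
\]
We shall use the following standard facts; see \cite{Ou} for (1) and \cite{Mo,AS,SC,LS} for (2).
\begin{enumerate}
\item The semigroup is analytic on $L^2(\mu)$, positive, contractive on each $L^p(\mu)$ for $1\le p\le\infty$, and strongly continuous on $L^1(\mu)$. If $\mu$ is finite, then $1\in W^{1,2}(\mu)$ and $\Ht_t$ preserves integrals.
\item For $f\in L^1(\mu)$, the function $\Ht_tf(x)$ has a continuous version on $M\times\R_+$, which we always choose. Convergence of $f$ in $L^1(\mu)$ implies locally uniform convergence of $\Ht_tf(x)$.
\end{enumerate}

By \eqref{sub}, it suffices to prove Theorem \ref{main} for $f\ge0$. Both $\Ht_*f$ and $N_\lambda$ are lower semicontinuous under pointwise convergence, and $\Ht_{1/k}\min(f,k)\to f$ in $L^1(\mu)$. By (2) and Fatou's lemma, we may therefore assume that
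\[
0\le f\in L^1(\mu)\cap D(\mathcal L),
\]
where $D(\mathcal L)$ is the domain in $L^2(\mu)$. We fix such an $f$ until the end of Section \ref{s:erg}, and write
\[
a(x,t)=\Ht_tf(x),\qquad \Av_tf(x)=\frac1t\int_0^ta(x,s)\,ds.
\]
For a.e.\ $x$, the function $a(x,\cdot)$ is locally absolutely continuous, with derivative $\dot a=\Ht_t\mathcal Lf$.

\begin{lemma}\label{energy}
Let $\beta>0$ and $u=\min(a,\beta)$. Then
\begin{equation}\label{en1}
\int_0^\infty\!\!\int|\nabla u|^2\,d\mu\,dt\le\Lambda\beta\,\|f\|_1
\end{equation}
and
\begin{equation}\label{en2}
\int_0^\infty\!\!\int\frac{|u(x,t)-\bar u(t)|^2}{r(x)^2}\,d\mu(x)\,dt\le C_2\Lambda\beta\,\|f\|_1 .
\end{equation}
Moreover, the mean $\bar u(t)$ is nondecreasing in $t$, and $0\le\bar u(t)\le\bar f$.
\end{lemma}

\begin{proof}
Let $\Phi(s)=\int_0^s\min(\sigma,\beta)\,d\sigma$, so that $0\le\Phi(s)\le\beta s$ for $s\ge0$. Then
\[
\frac d{dt}\int\Phi(a)\,d\mu=-\E(a,u)=-\int_{\{a<\beta\}}\langle A\nabla a,\nabla a\rangle\,d\mu\le-\Lambda^{-1}\int|\nabla u|^2\,d\mu .
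\]
Integration in $t$ gives \eqref{en1}, and then (H2) gives \eqref{en2}. The last assertion is trivial if $\mu$ is infinite. If $\mu$ is finite, integrate the inequalities $\Ht_s\big(u(\cdot,t)\big)\le u(\cdot,t+s)\le a(\cdot,t+s)$.
\end{proof}

\section{The maximal operator}\label{s:max}

We must estimate level sets at a height $\alpha>0$. If $\alpha<2C_1\bar f$, then $\mu(M)\le2C_1\|f\|_1/\alpha$ and there is nothing to prove. So from now on we assume that
\begin{equation}\label{alpha}
\alpha\ge2C_1\bar f ,
\end{equation}
and we let $G=\{x\in M:\Ht_*f(x)\le\alpha\}$.

\begin{proposition}\label{max}
One has $\mu(M\setminus G)\lesssim\|f\|_1/\alpha$.
\end{proposition}

\begin{proof}
Put $\beta=\alpha/C_1$, and suppose that $a(x,t)>\alpha$.

If $t\le r(x)^2$, then (H1) implies that $a(x,s)>\beta$ for $2t\le s\le3t$. Hence $\Av_{3t}f(x)>\beta/3$. By the Hopf--Dunford--Schwartz maximal inequality \cite[Section VIII.7]{DS}, such points $x$ form a set of measure $\lesssim\|f\|_1/\beta$.

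Let $E$ be the set of $x$ for which one can take $t>r(x)^2$, and let $u=\min(a,\beta)$. For $x\in E$, condition (H1) shows that $u(x,s)=\beta$ for all $s$ in an interval of length $r(x)^2$. Since $\bar u\le\beta/2$ by \eqref{alpha},
\[
\int_0^\infty\frac{|u(x,s)-\bar u(s)|^2}{r(x)^2}\,ds\ge\frac{\beta^2}4,\qquad x\in E .
\]
Now \eqref{en2} gives $\mu(E)\lesssim\|f\|_1/\beta$.
\end{proof}

This proves the first half of \eqref{mainineq}. In the next four sections we estimate the jumps at points of $G$, which we may assume to be nonempty.

\section{The time derivative}\label{s:der}

Define
\[
\theta(y,t)=\big(\rho(y,t)-2\dist(y,G)\big)_+ .
\]
Then $\theta=\rho$ on $G\times\R_+$, and almost everywhere
\begin{equation}\label{theta}
\theta\le\sqrt t,\qquad|\nabla\theta|\le3,\qquad\theta\,|\dot\theta|\le1/2 .
\end{equation}
If $\theta(y,t)>0$, there is an $x\in G$ with $2d(x,y)<\rho(y,t)$. Since $\rho(\cdot,t)$ is $1$-Lipschitz, we have $d(x,y)<\rho(x,t)$, and (H1) yields
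\[
a(y,t)\le C_1\,a\big(x,t+\rho(x,t)^2\big)\le C_1\alpha .
\]
Thus $\nabla a=\nabla\min(a,2C_1\alpha)$ where $\theta>0$, and \eqref{en1} implies
\begin{equation}\label{saw}
D:=\iint_{\{\theta>0\}}|\nabla a|^2\,d\mu\,dt\lesssim\alpha\|f\|_1 .
\end{equation}

\begin{proposition}\label{der}
One has
\[
\int_G\int_0^\infty\rho(x,t)^2\,|\dot a(x,t)|^2\,dt\,d\mu(x)\lesssim\alpha\|f\|_1 .
\]
\end{proposition}

\begin{proof}
Let $w=\dot a$ and, for $T<\infty$,
\[
I_T=\int_0^T\!\!\int\theta^2w^2\,d\mu\,dt .
\]
This is finite because $\|w(\cdot,t)\|_2\le\|\mathcal Lf\|_2$. We have $\dot w=\mathcal Lw$, and $\theta(\cdot,t)$ is bounded and Lipschitz. Hence \eqref{ell} and \eqref{theta} give, for a.e.\ $t$,
\begin{align*}
\frac d{dt}\int\theta^4w^2\,d\mu&=4\int\theta^3\dot\theta\,w^2\,d\mu-2\E(w,\theta^4w)\\
&\le2\int\theta^2w^2\,d\mu-\frac2\Lambda\int\theta^4|\nabla w|^2\,d\mu+24\Lambda\int\theta^3|w||\nabla w|\,d\mu\\
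&\le C\int\theta^2w^2\,d\mu-\frac1\Lambda\int\theta^4|\nabla w|^2\,d\mu .
\end{align*}
Since $\int\theta^4w^2\,d\mu\le t^2\|\mathcal Lf\|_2^2\to0$ as $t\to0$, it follows that
\[
\int_0^T\!\!\int\theta^4|\nabla w|^2\,d\mu\,dt\lesssim I_T .
\]
Next we use $w=\mathcal La$ and the Cauchy--Schwarz inequality:
\[
I_T=-\int_0^T\E(a,\theta^2w)\,dt\le\Lambda\int_0^T\!\!\int|\nabla a|\,\big(\theta^2|\nabla w|+6\theta|w|\big)\,d\mu\,dt\lesssim D^{1/2}I_T^{1/2}.
\]
So $I_T\lesssim D$. Let $T\to\infty$ and apply \eqref{saw}.
\end{proof}

\section{The case of large $t$}\label{s:large}

For $t\ge r(x)^2$ we can control the whole variation of order $2$.

\begin{proposition}\label{large}
There is a function $S_1\ge0$ with $\int_GS_1\,d\mu\lesssim\alpha\|f\|_1$ such that for a.e.\ $x\in G$
\[
\|a(x,\cdot)\|^2_{v(2),[r(x)^2,\infty)}\lesssim\alpha^2+S_1(x).
\]
\end{proposition}

\begin{proof}
Let $u=\min(a,\alpha)$, so that $u=a$ on $G\times\R_+$. Set
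\[
S_1(x)=\int_{r(x)^2}^\infty\Big(\frac{|u(x,t)-\bar u(t)|^2}{r(x)^2}+r(x)^2|\dot a(x,t)|^2\Big)\,dt .
\]
Its integral over $G$ is bounded by \eqref{en2} and Proposition \ref{der}.

Fix $x\in G$, write $r=r(x)$, and let $\mathcal I_k=[kr^2,(k+1)r^2)$ for $k\ge1$. Choose $\tau_k\in\mathcal I_k$ such that
\[
|a(x,\tau_k)-\bar u(\tau_k)|^2\le r^{-2}\int_{\mathcal I_k}|u(x,t)-\bar u(t)|^2\,dt .
\]
Let $m(t)=\bar u(\tau_k)$ for $t\in\mathcal I_k$. By Lemma \ref{energy} and \eqref{alpha}, the function $m$ is nondecreasing with values in $[0,\alpha]$, so its variation is at most $\alpha$. The difference $a(x,\cdot)-m$ satisfies the hypothesis of Lemma \ref{blocks} with
\[
c_k=|a(x,\tau_k)-\bar u(\tau_k)|+2r\Big(\int_{\mathcal I_k}|\dot a(x,t)|^2\,dt\Big)^{1/2}.
\]
Since $\sum c_k^2\lesssim S_1(x)$, the proposition follows.
\end{proof}

\section{The case of small $t$: the difference operator}\label{s:diff}

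For $t\le r(x)^2$ we split $\Ht_t$ into the ergodic average $\Av_t$ and the difference $\Ht_t-\Av_t$.

\begin{proposition}\label{diff}
There is a function $S_2\ge0$ with $\int_GS_2\,d\mu\lesssim\alpha\|f\|_1$ such that for a.e.\ $x\in G$
\[
\|\Ht_tf(x)-\Av_tf(x)\|^2_{v(2),(0,r(x)^2]}\lesssim S_2(x).
\]
\end{proposition}

\begin{proof}
Let $S_2(x)=\int_0^{r(x)^2}t\,|\dot a(x,t)|^2\,dt$. Its integral over $G$ is bounded by Proposition \ref{der}. Fix $x\in G$ and put $b(t)=a(x,t)-\Av_tf(x)$. As $a(x,\cdot)$ is bounded, an integration by parts gives
\[
b(t)=\int_0^t\frac st\;s\,\dot a(x,s)\,\frac{ds}s,\qquad t\,\dot b(t)=t\,\dot a(x,t)-b(t).
\]
The first formula is a convolution on the multiplicative group $\R_+$ with a kernel of integral $1$. Therefore
\[
\int_0^{r(x)^2}\big(|b(t)|^2+|t\,\dot b(t)|^2\big)\,\frac{dt}t\lesssim S_2(x).
\]
On an interval $(\tau/2,\tau]$, both $\sup|b|$ and the total variation of $b$ are controlled by the square root of the corresponding part of this integral. Apply Lemma \ref{blocks} with $\tau=2^{-k}r(x)^2$, $k\ge0$.
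\end{proof}

\section{The case of small $t$: the ergodic averages}\label{s:erg}

For $0<c<c'$, let $U_{c,c'}(x)$ be the supremum of those $J$ for which there exist $s_1<t_1<\dots<s_J<t_J$ with $\Av_{s_i}f(x)<c$ and $\Av_{t_i}f(x)>c'$. The next lemma is Bishop's inequality \cite{Bi}. We include its proof in the form needed here.

\begin{lemma}\label{bishop}
One has $(c'-c)\int U_{c,c'}\,d\mu\le\|f\|_1$.
\end{lemma}

\begin{proof}
By continuity and monotone convergence, we may restrict the times to $\{\delta,2\delta,\dots,n\delta\}$. Let $P=\Ht_\delta$, $g=\Av_\delta f$ and $g_j=P^jg$, so that $\sum_{j<k}g_j=k\,\Av_{k\delta}f$.

Consider finite lists $I$ of integers $0\le s_1\le t_1\le\dots\le s_J\le t_J\le n$, including the empty list. Define $\gamma_I=\sum_i(c't_i-cs_i)\ge0$ and
\[
\Sigma_I=\sum_i\sum_{s_i\le j<t_i}g_j-\gamma_I
=\sum_i\Big[\sum_{j<t_i}(g_j-c')-\sum_{j<s_i}(g_j-c)\Big].
\]
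Deleting a pair with $s_i=t_i$ does not decrease $\Sigma_I$. So $W=\max_I\Sigma_I$ is attained, and $0\le W\le\sum_{j<n}g_j\in L^1(\mu)$. At a given point $x$, take a maximizing list $I$ with as few pairs as possible, and let $J=J(x)$ be their number.

We claim that $U_{c,c'}(x)\le J$. Let $s_1'<t_1'<\dots<t'_{J'}$ be integers which, multiplied by $\delta$, are times as in the definition of $U_{c,c'}(x)$. Let $\pi(t)$ be the number of entries of $I$ that do not exceed $t$. If $\pi(s_i')=\pi(t_i')$ were even, or if $\pi(t_i')=\pi(s_{i+1}')$ were odd, we could insert the two points into $I$, and this would strictly increase $\Sigma_I(x)$. Hence neither case occurs. By induction, $\pi(t_i')\ge2i-1$ and $\pi(s'_{i+1})\ge2i$. Thus $2J\ge2J'-1$, and the claim follows.

By minimality, $s_i<t_i$ for all $i$, so only $s_1$ can vanish. Let $I^-$ be obtained by subtracting $1$ from each positive entry of $I$. Then $\gamma_I\ge\gamma_{I^-}+J(c'-c)$. Since $P$ is positive and $P1\le1$, we have at $x$
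\[
W=\Sigma_I\le g+P(\Sigma_{I^-}+\gamma_{I^-})-\gamma_I\le g+PW-J(c'-c).
\]
Integrate, using $\int PW\,d\mu\le\int W\,d\mu$ and $\|g\|_1\le\|f\|_1$.
\end{proof}

\begin{proposition}\label{erg}
Let $0<\lambda\le\alpha$. There is a function $S_3\ge0$ with $\int S_3\,d\mu\le18\,\alpha\|f\|_1$ such that for $x\in G$
\[
\lambda^2N_\lambda(\Av_tf(x):\R_+)\le3\alpha^2+S_3(x).
\]
\end{proposition}

\begin{proof}
For $x\in G$ we have $0\le\Av_tf(x)\le\alpha$. Each jump larger than $\lambda$ strictly crosses an interval $[k\lambda/3,(k+1)\lambda/3]$ with $1\le k\le3\alpha/\lambda$. This interval is crossed at most $2U_k(x)+1$ times, where $U_k=U_{k\lambda/3,(k+1)\lambda/3}$. Take $S_3=2\lambda^2\sum_kU_k$ and apply Lemma \ref{bishop}.
\end{proof}

\begin{proof}[End of the proof of Theorem \ref{main}]
Fix $\lambda>0$. If $\lambda\ge\alpha$, then $N_\lambda(a(x,\cdot):\R_+)=0$ on $G$. Assume that $\lambda<\alpha$. At most one jump can start before time $r(x)^2$ and end after it. We combine \eqref{sub} with Propositions \ref{large}, \ref{diff} and \ref{erg}, the last applied with $\lambda/2$. For a.e.\ $x\in G$ this gives
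\[
\lambda^2N_\lambda(a(x,\cdot):\R_+)\le C_3\big(\alpha^2+S(x)\big),
\]
where $S=S_1+S_2+S_3$ and $\int_GS\,d\mu\lesssim\alpha\|f\|_1$. By Proposition \ref{max} and Chebyshev's inequality,
\[
\mu\big\{\lambda N_\lambda^{1/2}>\sqrt{2C_3}\,\alpha\big\}\le\mu(M\setminus G)+\mu\{x\in G:S(x)>\alpha^2\}\lesssim\frac{\|f\|_1}\alpha .
\]
This bound is uniform in $\lambda$ and $\alpha$, and the theorem is proved.
\end{proof}

\section{Two classes of examples}\label{s:ex}

We use the parabolic Harnack inequality in the following form. Let $a\ge0$ be a weak solution of $\dot a=\mathcal La$ in $B(x,2\rho)\times(t-\rho^2,t+3\rho^2)$. Then $a(y,t)\le C\,a(x,s)$ for $d(x,y)\le\rho$ and $\rho^2\le s-t\le2\rho^2$, in each of these two situations:
\begin{enumerate}
\item $M=\R^n$ and $\rho|\nabla V|\le K$ in $B(x,2\rho)$; see \cite{Mo,AS};
\item $V=0$, $\mathrm{Ric}\ge-K$ and $\rho\le1$; see \cite{SC}, and \cite{LS} for nonsymmetric $A$.
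\end{enumerate}
The constant $C$ depends only on the dimension, $K$ and $\Lambda$.

\begin{proof}[Proof of Corollary \ref{cor:M}]
Take $r=1$. Then (H1) is given by (2), and (H2) is the spectral gap.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:Rn}]
Let $r=c_0(1+|\nabla V|^2)^{-1/2}$. By the first condition in \eqref{pot}, we can choose $c_0\in(0,1)$ so that $|\nabla r|\le1/4$. In $B(x,2r(x))$ we then have $r\ge r(x)/2$, and so $r(x)|\nabla V|\le2$. Thus (H1) follows from (1).

For $u\in C_c^\infty(\R^n)$, an integration by parts gives
\[
\int u^2\big(|\nabla V|^2-\Delta V\big)\,d\mu=2\int u\,\langle\nabla u,\nabla V\rangle\,d\mu .
\]
By the second condition in \eqref{pot} and the Cauchy--Schwarz inequality, there is a ball $B_0$ such that
\begin{equation}\label{hardy0}
\int\frac{u^2}{r^2}\,d\mu\lesssim\int|\nabla u|^2\,d\mu+\int_{B_0}u^2\,d\mu .
\end{equation}
This extends by density to $W^{1,2}(\mu)$.

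Suppose that $\mu$ is finite. Taking $u=1$, we see that $\int r^{-2}d\mu<\infty$. Let $u_0$ be the mean of $u$ over $B_0$. We apply \eqref{hardy0} to $u-u_0$ and use the Poincar\'e inequality in $B_0$, getting
\[
\int|u-u_0|^2r^{-2}\,d\mu\lesssim\int|\nabla u|^2\,d\mu .
\]
Since $r\le1$, the left-hand side controls $|\bar u-u_0|^2$, and (H2) follows.

Suppose that $\mu$ is infinite. We claim that the last term in \eqref{hardy0} is controlled by $\int|\nabla u|^2d\mu$. If not, there are $u_k$ with $\int_{B_0}u_k^2\,d\mu=1$ and $\|\nabla u_k\|_2\to0$. By the Poincar\'e inequality in balls, a subsequence converges in $L^2_{\mathrm{loc}}$ to a nonzero constant. Then \eqref{hardy0} and Fatou's lemma give $\int r^{-2}d\mu<\infty$, which is impossible. So (H2) holds in this case too.
\end{proof}

\section{A uniformly convex counterexample}\label{s:counter}

In this section $\mathcal L=\Delta-\langle\nabla V,\nabla\rangle$ in $\R^2$, with $V$ smooth and convex. The associated diffusion $Z=(X,Y)$ solves
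\[
dZ_t=-\nabla V(Z_t)\,dt+\sqrt2\,d\mathbf B_t,
\]
where $\mathbf B=(\mathbf B^1,\mathbf B^2)$ is a Brownian motion. It does not explode. By symmetry, if $Z_0$ has law $f\,d\mu$, then $Z_t$ has law $\Ht_tf\,d\mu$. The weak type constant of $\Ht_*$ is unchanged if we add a constant to $V$, or if we translate and dilate the plane.

\subsection{A potential with a large constant}

The potential below has a narrow valley along the $x$ axis, in which $X$ moves like a Brownian motion. Its walls can deliver mass to any chosen point of the valley at any chosen time.

\begin{proposition}\label{gadget}
For each $N\ge1$ there exist a smooth convex function $U$ on $\R^2$, a disc $\mathcal D$ and an $\eta>0$ with the following properties.
\begin{enumerate}
\item[(i)] $U(x,y)\le C_N(1+|y|)$ for $x\le0$.
\item[(ii)] If $V$ is smooth and convex and $|\nabla V-\nabla U|\le\eta$ in $\mathcal D$, then there are $0\le f\in L^1(\mu)$, $\lambda>0$ and a finite set $\mathcal T\subset[1,2]$ such that
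\[
\lambda\,\mu\Big\{\max_{t\in\mathcal T}\Ht_tf>\lambda\Big\}\gtrsim N\|f\|_1>0 .
\]
\end{enumerate}
\end{proposition}

\begin{proof}
For $\eps\in\{0,1\}^N$, let
\[
x_\eps=1+\sum_{k=1}^N\eps_k2^{-k},\qquad t_\eps=1+\sum_{k=1}^N\eps_k4^{-k},\qquad I_\eps=[x_\eps,x_\eps+2^{-N}).
\]
We allow errors of size $\sigma=c_0\,2^{-N}$, where the small absolute constant $c_0$ will be fixed at the end. Take smooth convex functions $\phi$ and $\psi$ on $\R$, both vanishing on $(-\infty,0]$, with $\phi'=1$ on $[1,\infty)$ and $\psi'(x)=x$ for $x\ge1/2$. Consider the convex potential
\[
U_0(x,y)=\tfrac12\,\omega y^2+\phi\big(y+\kappa\psi(x)-K\big).
\]
We shall choose $\kappa$, a time $h$, then $K$, and finally $\omega$. In Steps 1 and 2, $Z$ is the diffusion with potential $U_0$, started at any point of the box
\[
R_\eps=\big\{|x-x_\eps e^{\kappa t_\eps}|\le2^{-N-2},\ |y-e^{\omega t_\eps}|\le1\big\}.
\]

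\emph{Step 1: arrival.} We arrange that, with probability at least $1-\sigma$,
\begin{equation}\label{arrive}
|X_{t_\eps+h}-x_\eps|\le2^{-N}\quad\text{and}\quad|Y_{t_\eps+h}|\le1 .
\end{equation}
Let $\xi^{i,\kappa}_t=\sqrt2\int_0^te^{-\kappa(t-s)}d\mathbf B^i_s$. Then $\sup_{t\le2}|\xi^{i,\kappa}_t|\to0$ in probability as $\kappa\to\infty$. Fix $\kappa$ so that $\sup_{t\le2}|\xi^{1,\kappa}_t|\le2^{-N-2}$ outside an event of probability $\sigma/3$.

Since $0\le\phi'\le1$, we have $|Y_t-Y_0e^{-\omega t}-\xi^{2,\omega}_t|\le1/\omega$. So for any given $h$ and $K$, the following holds for large $\omega$ outside an event of probability $\sigma/3$:
\[
Y_t\ge K+1\ \text{ for }t\le t_\eps-h,\qquad |Y_{t_\eps+h}|\le1 .
\]
Off these two events, the drift of $X$ is $-\kappa\psi'(X)$ up to time $t_\eps-h$. The process $X_0e^{-\kappa t}+\xi^{1,\kappa}_t$ stays above $1/2$ up to that time, so it coincides with $X_t$. Hence
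\[
|X_{t_\eps-h}-x_\eps e^{\kappa h}|\le2^{-N-1}.
\]
The drift of $X$ is always at most $\kappa(|X|+1)$ in modulus. By Gronwall's inequality, we can thus fix $h\le4^{-N}/6$, independently of $K$ and $\omega$, so that
\[
x_\eps(e^{\kappa h}-1)+|X_{t_\eps+h}-X_{t_\eps-h}|\le2^{-N-1}
\]
outside a further event of probability $\sigma/3$. This gives \eqref{arrive}.

\emph{Step 2: motion in the valley.} In the region $\Omega=\{y+\kappa\psi(x)<K\}$, the coordinates move as a Brownian motion and an independent Ornstein--Uhlenbeck process of rate $\omega$. Fix $K$ so large that this product process, started in $[0,3]\times[-1,1]$, stays in $\Omega$ for one unit of time with probability at least $1-\sigma$. This can be done uniformly in $\omega$, since $\sup_{t\le1}|\xi_t^{2,\omega}|\le2\sqrt2\,\sup_{t\le1}|\mathbf B^2_t|$.

Write $\mathcal N(m,v)$ for the Gaussian law of mean $m$ and variance $v$, and let $\nu=\mathcal N(0,1/\omega)$. Fix $\omega$ large enough for Step 1, and also so that $\nu([-1,1])\ge1/2$ and $\mathcal N\big(ye^{-\omega s},(1-e^{-2\omega s})/\omega\big)$ is within $\sigma$ of $\nu$ in total variation whenever $|y|\le1$ and $s\ge4^{-N}/2$. The Markov property at time $t_\eps+h$ now yields:
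\begin{quote}
$(*)$ For $4^{-N}/2\le s\le1/2$, the law of $Z_{t_\eps+h+s}$ is within $O(\sigma)$, in total variation, of a mixture of measures $\mathcal N(x',2s)\otimes\nu$ with $|x'-x_\eps|\le2^{-N}$.
\end{quote}

\emph{Step 3: perturbation.} Let $\mathcal D$ be a disc containing $\Pi=[1,2]\times[-1,1]$, so large that from each point of each $R_\eps$ the path stays in $\mathcal D$ up to time $2$ with probability at least $1-\sigma$. To obtain $U$ from $U_0$, replace $y^2/2$ by a smooth, convex, Lipschitz function of $y$ that agrees with it in $\mathcal D$. Then (i) holds.

Take $\eta=\sigma$, and let $V$ be as in (ii). By Girsanov's theorem, the laws of the diffusions for $V$ and for $U_0$, run up to time $2$ and stopped on leaving $\mathcal D$, differ by $O(\eta)$ in total variation. So $(*)$ holds also for $V$. Since $\Pi\subset\Omega$, we may add a constant to $V$ so that $\mu\simeq dx\otimes\nu$ in $\Pi$.

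\emph{Step 4: all scales contribute at the same time.} Let $f\,d\mu$ be the average over $\eps$ of the uniform probability measures on the boxes $R_\eps$. Then $\|f\|_1=1$.

Fix $\eps$ and an index $k$ with $\eps_k=1$. Consider the $2^{N-k}$ words $\eps'$ with $\eps'_j=\eps_j$ for $j<k$ and $\eps_k'=0$. For these, $s=t_\eps-t_{\eps'}-h$ lies in $[4^{-k}/2,\,2\cdot4^{-k}]$. Also $|x-x'|\le3\cdot2^{-k}$ if $x\in I_\eps$ and $|x'-x_{\eps'}|\le2^{-N}$. Thus the density of $\mathcal N(x',2s)$ is $\gtrsim2^k$ in $I_\eps$. The boxes $R_{\eps'}$ carry total mass $2^{-k}$, and different values of $k$ give disjoint families of words. By $(*)$, there is an absolute $c>0$ such that
\[
\Ht_{t_\eps}f\ge c\sum_{k=1}^N\eps_k-e_\eps\quad\text{in }I_\eps\times[-1,1],
\]
where $e_\eps\ge0$ and $\int e_\eps\,d\mu\lesssim\sigma$.

Now $\mu(I_\eps\times[-1,1])\simeq2^{-N}$. If $c_0$ is small enough, Chebyshev's inequality shows that $e_\eps<c/4$ on at least half of this rectangle, in $\mu$-measure. At least half of the words satisfy $\sum_k\eps_k\ge N/2$. Therefore $\max_\eps\Ht_{t_\eps}f>cN/4$ on a set of measure $\gtrsim1$, which proves (ii).
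\end{proof}

\subsection{A single potential}

\begin{proof}[Proof of Theorem \ref{counter}]
Start with $V_0(z)=|z|^2/2$. Suppose that the smooth convex function $V_{N-1}$ has been defined, together with discs $\mathcal D_1,\dots,\mathcal D_{N-1}$. Choose $R\ge N$ so that $B(0,R)$ contains these discs, and take $U$, $\mathcal D$, $\eta$ from Proposition \ref{gadget}.

Let $z_N=(x_N,0)$ with $x_N>R$, let $0<\delta\le1/N$, and write $\zeta=(\zeta_1,\zeta_2)=(z-z_N)/\delta$. With $\phi$ as above, define
\[
V_N(z)=V_{N-1}(z)+\phi\big(U(\zeta)+\tfrac12\eta\,\zeta_1+C_N'\big),
\]
where $C_N'\ge0$ is so large that the argument of $\phi$ is at least $1$ for $\zeta\in\mathcal D$. The added term is smooth and convex. For $z\in B(0,R)$, property (i) shows that the argument of $\phi$ is at most
\[
\delta^{-1}\Big(C_N(1+R)+C_N'-\tfrac12\eta\,(x_N-R)\Big).
\]
We fix $x_N$ so large that this is negative; the choice does not depend on $\delta$. Then $V_N=V_{N-1}$ in $B(0,R)$. Next we fix $\delta$ so small that $\delta|\nabla V_{N-1}|\le\eta/2$ in $\mathcal D_N=z_N+\delta\mathcal D$. In the variable $\zeta$, we now have $|\nabla V_N-\nabla U|\le\eta$ in $\mathcal D$.

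The sequence $V_N$ is eventually constant on each ball. Its limit $V$ is smooth, satisfies $\nabla^2V\ge I_2$, and equals $V_N$ in $\mathcal D_N$. By (ii) and scaling, there are for each $N$ a function $f_N\ge0$, a number $\lambda_N>0$ and a finite set $\mathcal T_N\subset(0,2N^{-2}]$ such that
\begin{equation}\label{bad}
\lambda_N\,\mu(E_N)\gtrsim N\|f_N\|_1>0,\qquad E_N=\Big\{\max_{t\in\mathcal T_N}\Ht_tf_N>\lambda_N\Big\}.
\end{equation}
So $\Ht_*$ is not of weak type $(1,1)$.

Finally, if $0\le f\in L^1(\mu)$, then $\Ht_tf\to f$ a.e.\ along some sequence $t\to0$. Up to a null set, $\{\Ht_*f>2\lambda\}$ is therefore contained in $\{f\ge\lambda\}\cup\{N_\lambda(\Ht_tf:\R_+)\ge1\}$. Thus the jump inequality would imply the maximal inequality, and it fails as well.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:div}]
Multiply $f_N$ by a constant so that $\lambda_N=\sqrt N$ in \eqref{bad}. Let $F_N$ be the sum of $\lceil1/\mu(E_N)\rceil$ copies of $f_N$, each depending on a different factor $\R^2$ of the product. Then $\|F_N\|_1\lesssim N^{-1/2}$, and $\max_{t\in\mathcal T_N}\Ht_t^{\otimes\mathbb N}F_N>\sqrt N$ with probability at least $1-e^{-1}$.

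Use disjoint sets of factors for different $N$, and put $F=\sum_{j\ge1}F_{4^j}$. This function is integrable. The events just described are independent, so by the Borel--Cantelli lemma almost every point belongs to infinitely many of them. Since $\max\mathcal T_N\to0$, the corollary follows.
\end{proof}

\end{document}
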